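\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[all]{xy}

\def\Spec{\operatorname{Spec}}
\def\Ex{\operatorname{Ex}}
\def\U{\mathcal{U}}
\def\m{\mathfrak{m}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Algebraic stacks and their stalks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Let $G$ be a groupoid in schemes of finite presentation over a
commutative ring $R$. Its nerve $BG$ is a simplicial presheaf on the
big \'etale site of $R$, whose stalks are the spaces $BG(T)$ for
strictly henselian local $R$-algebras $T$. The stack of $G$-torsors
depends only on the local homotopy type of $BG$, and it is algebraic
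if the source map of $G$ is smooth. Smoothness of the source map is
not a homotopy invariant, however: one can pull $G$ back along any map
to its scheme of objects which has local sections. One would like to
decide whether the stack is algebraic by looking at the stalks.

The same question arises for any simplicial presheaf. Jardine's
cocycle categories \cite{J2} describe the maps between local homotopy
types without fibrant models or hypercovers, and they classify torsors
and gerbes. This gives non-abelian cohomology as a set. In algebraic
geometry one wants to know when such sets are the points of a
geometric object, meaning an Artin stack or, more generally, an
algebraic $n$-stack in the sense of Simpson \cite{Si} and
To\"en--Vezzosi \cite{TV}. The definition can be put in homotopy
theoretic terms \cite{Ho}, but it asks for a smooth atlas, and the
problem is to find one.

The standard tool is Artin's criterion \cite{A}, with its refinements
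\cite{CdJ}, \cite{Ha}, \cite{HR1}, \cite{St} and its extensions to
derived and higher stacks by Lurie \cite{L1}, \cite{L2} and Pridham
\cite{Pr}. These results construct a formal versal deformation, assume
that it is effective, and approximate it. They require the base to be
noetherian with regular formal fibres. Over a general ring no
criterion which tests only on noetherian algebras can be correct, as
Example \ref{ex 1} shows.

This paper gives a necessary and sufficient condition which is valid
over every ring and for all $n$, and which refers only to stalks.
Theorem \ref{th 2} says that a truncated simplicial presheaf $F$ on
finitely presented affine $R$-schemes has the local homotopy type of
an algebraic stack if and only if it has the following two properties.
All rings in their statements are strictly henselian local
$R$-algebras.
\begin{itemize}
\item[(S)] If $B \to D$ is a surjection with square zero kernel and
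$C \to D$ is any homomorphism, not necessarily local, then the diagram
\begin{equation*}
\xymatrix{
F(C \times_{D} B) \ar[r] \ar[d] & F(B) \ar[d] \\
F(C) \ar[r] & F(D)
}
\end{equation*}
is homotopy cartesian.
\item[(U)] If $T_{i}$, $i \in I$, is a family of rings with residue
fields $k_{i}$ and $\U$ is an ultrafilter on $I$, then the diagram of
ultraproducts
\begin{equation*}
\xymatrix{
F(\prod_{\U} T_{i}) \ar[r] \ar[d] & \prod_{\U} F(T_{i}) \ar[d] \\
F(\prod_{\U} k_{i}) \ar[r] & \prod_{\U} F(k_{i})
}
\end{equation*}
is homotopy cartesian.
\end{itemize}
Condition (S) is a strong form of Schlessinger's condition \cite{Sc},
of the kind used in \cite{Ha} and \cite{St}. Condition (U) says that a
family of points is bounded as soon as its family of closed points is
bounded. The two play the parts of the Mayer--Vietoris and wedge
axioms in Brown's representability theorem. There is no hypothesis on
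$R$, on formal deformations, on obstruction theories or on the
representability of the diagonal, and $F$ does not have to be extended
to derived rings.

There are two common situations in which one of the conditions, or
both, can be had for free. A truncated, locally fibrant simplicial
scheme which is finitely presented in each degree satisfies (U), so it
presents an algebraic stack if and only if it satisfies (S). No
flatness is assumed, and this answers the question about groupoids
above. Secondly, an arbitrary homotopy limit of algebraic stacks is
algebraic, provided only that it is truncated and preserves filtered
colimits of rings.

The proof does not use a formal deformation of $F$. One first finds a
finitely presented scheme $W$ over $F$, together with a
self-correspondence $e$ of $W$ which kills all obstructions to
lifting. A smooth chart is then cut out by solving a system of
polynomial equations which involves only $W$ and $e$. These data are
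defined over a finitely generated ring, whether or not $F$ is, and the
system is solved there by the strong approximation theorem
\cite{PP}, \cite{Po}.

Several ingredients have precedents. Bhatt \cite[Theorem 1.2]{Bh}
proved that quasi-compact quasi-separated algebraic spaces preserve
products of rings, and Theorem \ref{th 12} can be read as a converse
to results of that kind. The use of ultraproducts to detect finiteness
in a topos goes back to Makkai \cite{Ma}. Infinite products of square
zero extensions are used to prove openness of versality in \cite{Ha}
and \cite{St}, and Lemma \ref{lem 7} adapts that idea. Lemma
\ref{lem 6} is a non-noetherian relative of the Nakayama lemma of Ogus
and Bergman \cite{OB}.

Section 1 contains the definitions and reduces Theorem \ref{th 2} to
the existence of charts, which is proved in Section 2. The remaining
sections give applications. Section 3 treats stacks of finite
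presentation and simplicial schemes, and includes a statement for
objects which are not truncated. Section 4 deals with homotopy limits
and non-abelian cohomology, and Section 5 gives a criterion for
rigidity.

\section{Stalks}

Fix a commutative ring $R$. Diagrams of spaces are homotopy coherent,
and all limits, colimits and fibres of spaces are taken in the
homotopy sense. A {\it strictly local} ring is a strictly henselian
local $R$-algebra. Homomorphisms of such rings need not be local.

A simplicial presheaf $X$ on the \'etale site of finitely presented
affine $R$-schemes extends to all $R$-algebras by filtered colimits.
Its values on strictly local rings are its stalks, and these detect
local weak equivalences \cite{GK}. Replacing $X$ by a fibrant model
does not change the stalks, and produces a functor which preserves
finite products. We therefore use the word {\it presheaf} for a
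functor $F$ from $R$-algebras to spaces which preserves filtered
colimits and finite products. For finitely presented affine $V$, maps
from $V$ to the fibrant model are represented by cocycles
$V \xleftarrow{\simeq} Z \to X$, by \cite{J2}.

A functor is {\it truncated} if all of its values are $n$-truncated
for some fixed $n$. A {\it stack} is a truncated presheaf which
satisfies \'etale descent. If the stalks of $X$ are $n$-truncated then
its fibrant model defines a stack, because totalizations of
$n$-truncated spaces commute with filtered colimits.

Recall the definition of algebraic stacks from \cite{Si}, \cite{TV}.
Affine schemes are $(-1)$-geometric. A functor $F$ with \'etale
descent is $m$-geometric if its diagonal is representable by
$(m-1)$-geometric objects, and there is a smooth local epimorphism to
$F$ from a disjoint union of affine schemes. Smoothness is defined
inductively, on atlases. An {\it algebraic stack} is a functor which
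is $m$-geometric for some $m$. Algebraic spaces and Artin stacks are
examples, with no separation conditions. An algebraic stack is a stack
in the sense above if it is locally of finite presentation over $R$.

Suppose that $\U$ is an ultrafilter on a set $I$. The ultraproduct of
a family of rings or spaces is
\begin{equation*}
Z_{\U} = \prod\nolimits_{\U} Z_{i}
= \varinjlim_{S \in \U}\ \prod_{i \in S} Z_{i}.
\end{equation*}
Ultraproducts commute with finite limits and with $\pi_{0}$. An
ultraproduct of strictly local rings is strictly local, and its
residue field is the ultraproduct of the residue fields. A presheaf
$F$ preserves filtered colimits, so the projections induce a map
$F(T_{\U}) \to \prod_{\U}F(T_{i})$. These are the horizontal maps in
condition (U).

Conditions (S) and (U) are invariant under local weak equivalence. The
class of presheaves which satisfy them is closed under finite limits,
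and under restriction to $R'$-algebras for any $R \to R'$. In
particular, if $F$ satisfies them and $x,x' \in F(A)$, then so does
the {\it path presheaf} of $x$ and $x'$, which sends an $A$-algebra
$A'$ to the space of paths from $x$ to $x'$ in $F(A')$. Observe also
that (U) implies that the diagram
\begin{equation}\label{eq 1}
\xymatrix{
F(B_{\U}) \ar[r] \ar[d] & \prod_{\U} F(B_{i}) \ar[d] \\
F(A_{\U}) \ar[r] & \prod_{\U} F(A_{i})
}
\end{equation}
is cartesian for every family of surjections $B_{i} \to A_{i}$ of
strictly local rings, since $B_{i}$ and $A_{i}$ have the same residue
field.

\begin{example}\label{ex 1}
Suppose that $R$ is a strictly henselian valuation ring of rank one
whose maximal ideal satisfies $\m = \m^{2}$, and choose
$0 \ne \pi \in \m$. Let $F(A)$ be a point if $A$ is a product of a
ring in which $\pi$ is nilpotent and a ring in which $\pi$ is a unit,
and let it be empty otherwise. If $A$ is noetherian then $\m A$ is
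generated by an idempotent, so that $F$ agrees with $\Spec R$ on all
noetherian $R$-algebras. The stack $F$ satisfies (S). It fails (U) for
the rings $R/\pi^{i}$, so it is not algebraic, by Lemma \ref{lem 3}
below.

Now let $R$ be a field. Consider the subsheaf of
$\Spec R[t,\epsilon]/(\epsilon^{2})$ whose stalks consist of the pairs
$(t,\epsilon)$ such that $t$ is a unit or $\epsilon = 0$. This sheaf
satisfies (U), and it satisfies (S) for local homomorphisms $C \to D$.
It fails (S) when $C$ is the strict henselization of $R[t]$ at the
origin, $D$ is a separable closure of its fraction field and
$B = D[\epsilon]$. Non-local homomorphisms must therefore be allowed.
\end{example}

\begin{theorem}\label{th 2}
Suppose that $R$ is a commutative ring and that $F$ is a stack over
$R$. Then $F$ is an algebraic stack, locally of finite presentation
over $R$, if and only if it satisfies {\rm (S)} and {\rm (U)}.
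\end{theorem}

Say that a map $G \to F$ is {\it formally smooth} if the map
\begin{equation}\label{eq 2}
G(B) \to G(A) \times_{F(A)} F(B)
\end{equation}
is surjective in path components for every surjection $B \to A$ of
strictly local rings with square zero kernel.

Two standard facts will be used. First, if $G \to F$ is representable
by smooth algebraic stacks, then (\ref{eq 2}) is surjective in path
components for {\it every} surjection $B \to A$ of strictly local
rings. Indeed, an $A$-point of $G \times_{F} \Spec B$ lifts to an
affine chart, which is smooth over $B$, and Hensel's lemma applies.
Secondly, a formally smooth, finitely presented map of affine schemes
is smooth. To see this, embed the source in an affine space over the
target, and test on the strict henselizations of its first
infinitesimal neighbourhood; the conormal sequence then splits at
every point. It follows from these two facts that an algebraic stack
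which is formally smooth and locally of finite presentation over a
ring is smooth over that ring.

We deduce Theorem \ref{th 2} from the next two statements. The second
carries the weight of the argument, and it assumes neither truncation
nor descent.

\begin{lemma}\label{lem 3}
Every algebraic stack $F$ satisfies {\rm (S)}, as well as the
following condition:
\begin{itemize}
\item[{\rm (P)}] for each family of strictly local rings $T_{i}$ with
residue fields $k_{i}$, the map
\begin{equation*}
F(\textstyle\prod T_{i}) \to
F(\textstyle\prod k_{i}) \times_{\prod F(k_{i})} \textstyle\prod F(T_{i})
\end{equation*}
is a weak equivalence.
\end{itemize}
A presheaf which satisfies {\rm (P)} also satisfies {\rm (U)}.
\end{lemma}

\begin{theorem}\label{th 4}
Suppose that the presheaf $F$ satisfies {\rm (S)} and {\rm (U)}, and
that $v \in F(k)$, where $k$ is a separably closed field over $R$.
Then there is a finitely presented affine $R$-scheme $V$ and a
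formally smooth map $V \to F$ such that $v$ lifts to $V(k)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th 2}]
The conditions are necessary by Lemma \ref{lem 3}. Conversely, we show
that an $n$-truncated stack $F$ which satisfies them is
$(n+1)$-geometric and locally of finite presentation, by induction on
$n$ and for all base rings at once. If $n=-2$ then $F = \Spec R$.

Suppose that $n > -2$. The path presheaves of $F$ are
$(n-1)$-truncated stacks which satisfy (S) and (U). The diagonal of
$F$ is therefore representable by $n$-geometric stacks which are
locally of finite presentation, and the same is true of any map
$V \to F$ with $V$ affine and finitely presented. Such a map is smooth
if it is formally smooth. Form the disjoint union of a set of
representatives for these smooth maps. It is surjective on separably
closed fields by Theorem \ref{th 4}, hence on all stalks by
smoothness, and so it is an atlas.
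\end{proof}

\begin{proof}[Proof of Lemma \ref{lem 3}]
We first show that the two comparison maps are surjective in path
components.

Take a point of $F(C) \times_{F(D)} F(B)$. Its component in $F(C)$
lifts to an affine scheme $V$ which is smooth over $F$. By smoothness,
the induced $D$-point of $V$ extends to a $B$-point over the given
point of $F(B)$. We obtain an element of
$V(C) \times_{V(D)} V(B) = V(C \times_{D} B)$, as required.Take a point of the target in (P). Every faithfully flat \'etale
algebra over $\prod k_{i}$ has a $k_{i}$-point over each factor, and
hence has a retraction. The given point of $F(\prod k_{i})$ therefore
lifts to an affine scheme $V$ which is smooth over $F$. Each induced
$k_{i}$-point of $V$ extends to a $T_{i}$-point over the given point
of $F(T_{i})$, and these define an element of $V(\prod T_{i})$.

The maps which the comparison maps induce on path spaces are the
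comparison maps for path stacks of $F$. These path stacks are
algebraic over $C \times_{D} B$ or over $\prod T_{i}$, respectively.
All maps of iterated path spaces are therefore surjective in path
components, and the comparison maps are weak equivalences.

The diagram in (U) is the filtered colimit of the diagrams in (P) for
the subfamilies indexed by $S \in \U$. This gives the last statement.
\end{proof}

\section{Charts}

This section is devoted to the proof of Theorem \ref{th 4}. Throughout,
$F$ is a presheaf which satisfies (S) and (U).

\subsection{Extensions}

An {\it $F$-ring} is a pair $(A,x)$ with $A$ strictly local and
$x \in F(A)$. A map $(B,y) \to (A,x)$ is an $R$-algebra homomorphism
together with a path from the image of $y$ to $x$. Such a map is an
{\it extension} of $(A,x)$ by the $A$-module $M$ if $B \to A$ is
surjective with square zero kernel identified with $M$. The extension
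{\it splits} if it has a section as a map of $F$-rings.

Condition (S) allows one to pull back extensions. Given a map
$(C,z) \to (A,x)$, there is an extension of $(C,z)$ with underlying
ring $C \times_{A} B$, which maps to $(B,y)$ compatibly. Condition (U)
allows one to combine infinitely many of them:

\begin{lemma}\label{lem 5}
Suppose that $(B_{i},y_{i})$, $i \in I$, is a set of extensions of
$(A,x)$, and let $B$ be the fibre product of the rings $B_{i}$ over
$A$. Then there is an extension $(B,y)$ of $(A,x)$ such that each
projection underlies a map of extensions $(B,y) \to (B_{i},y_{i})$.
\end{lemma}

\begin{proof}
For a ring $B'$ over $A$, write $\Phi(B')$ for the fibre of
$F(B') \to F(A)$ over $x$. For $S \subset I$, let $B_{S}$ be the fibre
product over $A$ of the $B_{i}$ with $i \in S$. Call $S$ admissible if
some element of $\pi_{0}\Phi(B_{S})$ maps to $[y_{i}]$ for all
$i \in S$. Subsets of admissible sets are admissible, and so are
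finite unions, by (S).

If $I$ is not admissible, there is an ultrafilter $\U$ which contains
no admissible set. Let $A_{\U}$ be the ultrapower of $A$. Then
$\varinjlim_{S \in \U} B_{S} = A \times_{A_{\U}} B_{\U}$, so that (S)
and (\ref{eq 1}) give weak equivalences
\begin{equation*}
\varinjlim_{S \in \U} \Phi(B_{S}) \simeq
\Phi(A \times_{A_{\U}} B_{\U}) \simeq
\prod\nolimits_{\U} \Phi(B_{i}).
\end{equation*}
The composite is induced by the projections. A preimage of the family
$(y_{i})$ shows that some member of $\U$ is admissible, which is a
contradiction.
\end{proof}

\begin{lemma}\label{lem 6}
Suppose that $(A,x)$ is an $F$-ring, where $A$ is a strict
henselization of a finitely presented $R$-algebra and has residue
field $k$. If all extensions of $(A,x)$ by $k$ split, then all
extensions of $(A,x)$ split.
\end{lemma}

\begin{proof}
Write $\Ex(M)$ for the set of equivalence classes of extensions by
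$M$. Pushout of square zero extensions makes $\Ex$ a functor of $M$.
This functor preserves finite products by (S), so it is an additive
functor to abelian groups. The zero element is the class of the split
extension.

The functor $\Ex$ is half exact. Indeed, suppose that $M' \subset M$
and that the class of $(B,y)$ maps to zero in $\Ex(M/M')$. Then there
is a map of $F$-rings $A \to B/M'$ which is a section over $A$. The
pullback of the extension $B \to B/M'$ along this map is an extension
of $(A,x)$ by $M'$ which induces $(B,y)$.

Every class in $\Ex(M)$ comes from a finitely generated submodule of
$M$. To see this, write $A = Q/K$, where $Q$ is a strict henselization
of a polynomial ring over $R$ and $K$ is a finitely generated ideal.
Given $(B,y)$, the map $Q \to A$ lifts to $B$. Its image $B_{0}$
surjects onto $A$ with finitely generated kernel $M_{0}$. The ring $B$
is the filtered union of the extensions $B_{0} + M'$, where
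$M' \supset M_{0}$ is finitely generated, and $F$ preserves filtered
colimits.

Apply Lemma \ref{lem 5} to a set of representatives for all extensions
by finitely generated modules, and then pass to a finitely generated
submodule of the kernel. We obtain a finitely generated module $M$ and
a class $\xi \in \Ex(M)$ such that every class in every $\Ex(N)$ has
the form $u_{\ast}\xi$ for some $u: M \to N$.

Let $\m$ be the maximal ideal of $A$. The group $\Ex(M/\m M)$ is zero
by assumption, so $\xi$ comes from $\Ex(\m M)$. It follows that
$\xi = u_{\ast}\xi$ for an endomorphism $u$ of $M$ with image in
$\m M$. The map $1-u$ is an automorphism by the Cayley--Hamilton
theorem, and $(1-u)_{\ast}\xi = 0$. Thus $\xi = 0$, and so $\Ex = 0$.
\end{proof}

\subsection{Lifting problems}

Suppose that $W \to F$ is a map of presheaves. Write $W(A,x)$ for the
fibre of $W(A) \to F(A)$ over $x$. Its points are the {\it lifts} of
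$(A,x)$ to $W$.

Let $e: W' \to W$ be a map over $F$ between finitely presented affine
schemes. A {\it lifting problem} for $e$ consists of an extension
$(B,y) \to (A,x)$ and a lift $a \in W'(A,x)$. It is {\it solvable} if
$e(a)$ is in the image of
\begin{equation*}
\pi_{0}W(B,y) \to \pi_{0}W(A,x).
\end{equation*}
Say that $e$ is {\it flexible} if all of its lifting problems are
solvable. In particular, $W \to F$ is formally smooth if and only if
the identity of $W$ is flexible.

The strict henselization of $W'$ at a point $\sigma$ is an $F$-ring,
and it has a tautological lift to $W'$. A lifting problem which
involves this $F$-ring and this lift will be called {\it tautological}
at $\sigma$.

\begin{lemma}\label{lem 7}
Suppose that all tautological lifting problems for $e$ at $\sigma$ are
solvable. Then the restriction of $e$ to some affine open
neighbourhood of $\sigma$ is flexible.
\end{lemma}

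\begin{proof}
The {\it centre} of a lifting problem is the image in $W'$ of the
closed point of $\Spec A$. If the conclusion fails, then each affine
open neighbourhood $i$ of $\sigma$ contains the centre of an
unsolvable problem
\begin{equation*}
(B_{i},y_{i}) \to (A_{i},x_{i}), \qquad a_{i} \in W'(A_{i},x_{i}).
\end{equation*}
Choose an ultrafilter $\U$ on the set of these neighbourhoods which
contains the set $\{ i \mid i \subset i_{0} \}$ for each $i_{0}$.

The points $a_{i}$ define an element of $W'(A_{\U})$, and hence a
point $x \in F(A_{\U})$. Since (\ref{eq 1}) is cartesian, the points
$y_{i}$ define an extension $(B_{\U},y)$ of $(A_{\U},x)$. The
resulting lifting problem is unsolvable, because a solution would
induce solutions for all $i$ in some member of $\U$. Its centre lies
in every neighbourhood of $\sigma$.

The map $\Spec A_{\U} \to W'$ therefore factors through the local
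scheme of $W'$ at $\sigma$. It lifts to the strict henselization,
which is faithfully flat and ind-\'etale over the local ring, because
$A_{\U}$ is strictly local. Pull back the extension $(B_{\U},y)$ to
this strict henselization, using (S). The result is a tautological
problem at $\sigma$. Any solution of it maps to a solution over
$B_{\U}$, and this is a contradiction.
\end{proof}

\subsection{A flexible correspondence}

Suppose from now on that $k$ is a separably closed field, that the map
$R \to k$ is {\it surjective}, and that $v \in F(k)$. Say that an
$F$-ring $(T,x)$ is {\it based at $v$} if the residue field of $T$ is
the $R$-algebra $k$ and the image of $x$ in $F(k)$ is in the path
component of $v$.

\begin{lemma}\label{lem 8}
There is a finitely presented affine scheme $W$ over $F$ with the
following properties:
\begin{itemize}
\item[1)] Every $F$-ring which is based at $v$ lifts to $W$.
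\item[2)] Let $\Omega \subset W(k)$ be the preimage of the path
component of $v$. Then there is an \'etale map $p: W' \to W$ of affine
schemes with $\Omega \subset p(W'(k))$, and a flexible map
$e: W' \to W$ over $F$. Here $W'$ maps to $F$ through $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal{W}$ be a set of representatives for the finitely
presented affine schemes over $F$. These schemes are closed under
finite disjoint unions. If none of them satisfies 1), then for each
finite subset $i \subset \mathcal{W}$ there is an $F$-ring
$(T_{i},x_{i})$, based at $v$, which lifts to no member of $i$. Choose
an ultrafilter $\U$ which contains the set $\{ i \mid W \in i \}$ for
each $W \in \mathcal{W}$. The reductions of the $x_{i}$ are all
induced by the image of $v$ in $F(k_{\U})$, so (U) gives a point of
$F(T_{\U})$ which maps to the family $(x_{i})$. This point lifts to
some $W \in \mathcal{W}$, since $F$ preserves filtered colimits. Then
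$(T_{i},x_{i})$ lifts to $W$ for all $i$ in some member of $\U$, which
is a contradiction.

Fix $W$ as in 1), and take $w \in \Omega$. The henselization $A$ of
$W$ at $w$ has residue field $k$, since $R \to k$ is surjective. It is
an $F$-ring $(A,x)$ which is based at $v$, and all of its extensions
are based at $v$.

We claim that some element of the set $\pi_{0}W(A,x)$ extends over
every extension of $(A,x)$. Otherwise, choose for each element an
extension over which it does not extend, and combine these into a
single extension $(B,y)$ by Lemma \ref{lem 5}. There is a lift of
$(B,y)$ to $W$, by 1). Its image in $\pi_{0}W(A,x)$ extends over all
of the chosen extensions, including its own. This proves the claim.

A lift as in the claim is defined on an affine \'etale neighbourhood
$W'_{w}$ of $w$, where it is a map $W'_{w} \to W$ over $F$. By Lemma
\ref{lem 7} this map is flexible after shrinking $W'_{w}$. The set
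$\Omega$ lies in the noetherian space $W \otimes_{R} k$, so it is
covered by the images of finitely many of the $W'_{w}$. Let $W'$ be
their disjoint union. Each point of $\Omega$ lifts to $W'(k)$, because
$k$ is separably closed.
\end{proof}

\subsection{Approximation}

The presheaf $F$ plays no role in this subsection. We need the strong
approximation theorem, which combines \cite{PP} and \cite{Po}:

\begin{theorem}[Pfister--Popescu, Popescu]\label{th 9}
Suppose that $(O,\m)$ is an excellent henselian local ring. For each
finite system of polynomial equations over $O$ and each $c \geq 1$
there is a number $\nu \geq c$ such that every solution modulo
$\m^{\nu}$ is congruent modulo $\m^{c}$ to a solution in $O$.
\end{theorem}

This will only be applied to strict henselizations of finitely
generated rings. Write
\begin{equation*}
\Lambda = k[s_{1}, \dots ,s_{d}]/(s_{1}, \dots ,s_{d})^{2}.
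\end{equation*}

\begin{lemma}\label{lem 10}
Suppose that $p,e: W' \to W$ are maps of finitely presented affine
$R$-schemes with $p$ \'etale, and that $\tau_{n} \in W'(\Lambda)$,
$n \geq 0$, satisfy $p(\tau_{n+1}) = e(\tau_{n})$. Then there is a
finitely presented affine $R$-scheme $V$, a map $q: V \to W'$ and a
point $\delta \in V(\Lambda)$ such that:
\begin{itemize}
\item[1)] $q(\delta) = \tau_{n}$ for some $n$.
\item[2)] Suppose that $B \to A$ is a surjection of local $R$-algebras
with residue field $k$, whose kernel is killed by the maximal ideal of
$B$. Suppose that $a \in V(A)$ has the same image in $V(k)$ as
$\delta$. If $eq(a)$ lifts to $W(B)$, then $a$ lifts to $V(B)$.
\end{itemize}
\end{lemma}

\begin{proof}
Present $W'$ and $W$ as closed subschemes of affine spaces, defined by
column vectors of polynomials $g$ and $f$ respectively. Let $E$ be a
polynomial map of these affine spaces which induces $e$.

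Choose a finitely generated subring $R_{0} \subset R$ over which all
of this is defined, and over which $p$ is defined and \'etale. We keep
the same notation for the models over $R_{0}$. Let $k_{0}$ be the
separable closure in $k$ of the field generated by the image of
$R_{0}$, and put $\Lambda_{0} = k_{0}[s]/(s)^{2}$. After enlarging
$R_{0}$ we can assume that $\tau_{0} \in W'(\Lambda_{0})$. Then all
$\tau_{n}$ are in $W'(\Lambda_{0})$, since $p$ is \'etale and $k_{0}$
is separably closed.

Let $(O,\m)$ be the strict henselization of $R_{0}[s]$ at the
$k_{0}$-point $s=0$. There is a surjection $O \to \Lambda_{0}$ whose
kernel $\mathfrak{a}$ contains $\m^{2}$. Consider the system of
equations
\begin{equation}\label{eq 3}
g(z) = Y \cdot f(E(z))
\end{equation}
over $O$, in which the unknowns are a vector $z$ and a matrix $Y$. Let
$\nu$ be the number given by Theorem \ref{th 9} for this system and
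for $c=2$.

We construct a solution modulo $\m^{\nu}$. Consider the ideals
$\mathfrak{b}$ with
$\m^{\nu} \subset \mathfrak{b} \subset \mathfrak{a}$ such that some
$\tau_{n}$ lifts to $W'(O/\mathfrak{b})$. The ideal $\mathfrak{a}$ is
one of these, and $O/\m^{\nu}$ is artinian, so we can choose
$\mathfrak{b}$ to be minimal. Let $z$ be a vector over $O$ which
represents such a lift of $\tau_{n}$. The entries of $g(z)$ and of
$f(E(z))$ lie in $\mathfrak{b}$. Let $\Theta$ be the Jacobian matrix
of $f$ at the $k_{0}$-point $E(z) \bmod \m$. Let $L$ be the
$O$-module of row vectors $\lambda$ whose reductions modulo $\m$
satisfy $\bar{\lambda}\Theta = 0$. We claim that
\begin{equation}\label{eq 4}
\mathfrak{b} = L \cdot f(E(z)) + \m^{\nu}.
\end{equation}

If not, then by Nakayama's lemma the right hand side is contained in
an ideal $\mathfrak{b}' \subset \mathfrak{b}$ with
$\mathfrak{b}/\mathfrak{b}' \cong k_{0}$. The class of $f(E(z))$ is a
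vector with entries in $\mathfrak{b}/\mathfrak{b}'$, and it is killed
by every row vector over $k_{0}$ which kills $\Theta$. It is therefore
equal to $\Theta h$, for some vector $h$ with entries in
$\mathfrak{b}/\mathfrak{b}'$. By Taylor's formula, $E(z) - h$ is a
point of $W(O/\mathfrak{b}')$. This point lifts
$e(\tau_{n}) = p(\tau_{n+1})$, and $p$ is \'etale, so $\tau_{n+1}$
lifts to $W'(O/\mathfrak{b}')$. This contradicts the minimality of
$\mathfrak{b}$, and proves (\ref{eq 4}).

It follows from (\ref{eq 4}) that there is a matrix $Y$ with
$\bar{Y}\Theta = 0$ such that (\ref{eq 3}) holds modulo $\m^{\nu}$.
Replace $(z,Y)$ by an exact solution which is congruent to it modulo
$\m^{2}$. The image of $z$ over $\Lambda_{0}$ is still $\tau_{n}$, and
the matrices $\bar{Y}$ and $\Theta$ are unchanged.

This solution is defined over an \'etale $R_{0}[s]$-algebra $O_{1}$
which maps to $O$. The $R$-algebra $Q = O_{1} \otimes_{R_{0}} R$ is
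smooth, and it maps to $\Lambda$. Set
\begin{equation*}
V = \Spec Q/(g(z)).
\end{equation*}
The vector $z$ defines $q: V \to W'$, and the map $Q \to \Lambda$
defines a point $\delta$ with $q(\delta) = \tau_{n}$.

To prove 2), lift the composite $Q \to Q/(g(z)) \xrightarrow{a} A$ to
a map $Q \to B$, and use this map to evaluate $z$ and $Y$ in $B$. Let
$b \in W(B)$ be a lift of $eq(a)$. Then $E(z) = b + h$, where the
entries of $h$ lie in the kernel of $B \to A$. This kernel is killed
by the maximal ideal, so $f(E(z)) = \Theta h$, and (\ref{eq 3}) gives
\begin{equation*}
g(z) = \bar{Y}\Theta h = 0
\end{equation*}
in $B$. The map $Q \to B$ is therefore a point of $V(B)$.
\end{proof}

\subsection{Construction of a chart}

\begin{proof}[Proof of Theorem \ref{th 4}]
Suppose first that $R \to k$ is surjective.

Apply Lemma \ref{lem 5} to representatives for all extensions of
$(k,v)$ whose underlying $R$-algebra is the ring of dual numbers
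$k[\epsilon]$. The resulting ring is a filtered union of algebras of
the form $\Lambda$. There is therefore an extension $(\Lambda,t)$ of
$(k,v)$, for some $d$, with the following property:
\begin{itemize}
\item[$(\ast)$] every path component of the fibre of
$F(k[\epsilon]) \to F(k)$ over the image of $t$ is induced from $t$ by
a $k$-algebra map $\Lambda \to k[\epsilon]$.
\end{itemize}
This property depends only on the path component of $t$ in
$F(\Lambda)$.

Take $W$, $W'$, $p$ and $e$ as in Lemma \ref{lem 8}. The $F$-ring
$(\Lambda,t)$ lifts to $W$. Any lift has its closed point in $\Omega$,
so it has the form $p(\tau)$ for some $\tau \in W'(\Lambda)$. Since
$e$ is a map over $F$, the point $e(\tau)$ is again a lift of
$(\Lambda,t)$. In this way we obtain a sequence $\tau_{n}$ as in Lemma
\ref{lem 10}, all of whose terms map to the path component of $t$.

Let $V$, $q$ and $\delta$ be given by Lemma \ref{lem 10}, and map $V$
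to $F$ through $q$. The closed point $\sigma \in V(k)$ of $\delta$ is
a lift of $v$. Let $(A,x)$ be the henselization of $V$ at $\sigma$,
and let $a \in V(A)$ be the tautological point. The point $\delta$
induces a map $A \to \Lambda$, and the image of $x$ under this map has
property $(\ast)$.

Suppose that $(B,y)$ is an extension of $(A,x)$ by $k$. The point
$eq(a)$ lifts to $W(B)$ because $e$ is flexible, so $a$ lifts to
$V(B)$ by Lemma \ref{lem 10}. This lift extends to a section of the
ring homomorphism $B \to A$, whence
$B \cong A \times_{k} k[\epsilon]$. By (S), the projection
$B \to k[\epsilon]$ identifies the fibre of $F(B) \to F(A)$ over $x$
with the fibre of $F(k[\epsilon]) \to F(k)$ over the image of $x$.
According to $(\ast)$, the class of $y$ in the latter fibre is induced
from $x$ by a composite $\theta: A \to \Lambda \to k[\epsilon]$. The
map
\begin{equation*}
(1,\theta): A \to A \times_{k} k[\epsilon] \cong B
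\end{equation*}
then underlies a splitting of $(B,y)$.

Lemma \ref{lem 6} now implies that all extensions of $(A,x)$ split.
All tautological lifting problems at $\sigma$ for the identity of $V$
are therefore solvable. By Lemma \ref{lem 7}, the inclusion of some
affine open neighbourhood of $\sigma$ is flexible. Solutions of its
lifting problems land in the same neighbourhood, so this neighbourhood
is formally smooth over $F$.

In general, choose a polynomial ring $R'$ over $R$, on a possibly
infinite set of variables, which surjects onto $k$. The case already
proved gives a finitely presented affine $R'$-scheme $V'$, formally
smooth over the restriction of $F$ to $R'$-algebras, to which $v$
lifts. There is a subring $R_{1} \subset R'$ generated over $R$ by
finitely many of the variables, and a finitely presented affine
$R_{1}$-scheme $V$ over $F$, such that $V' = V \otimes_{R_{1}} R'$
over $F$. Suppose given a lifting problem for the identity of $V$,
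with rings $B \to A$. The $R_{1}$-algebra structure of $A$ extends to
an $R'$-algebra structure, which in turn lifts to $B$. We obtain a
lifting problem for $V'$, and its solution projects to a solution for
$V$. Thus $V \to F$ is formally smooth.
\end{proof}

A first consequence is a form of Hensel's lemma for maps which are not
known to be representable.

\begin{corollary}\label{cor 11}
Suppose that $G \to F$ is a formally smooth map of presheaves which
satisfy {\rm (S)} and {\rm (U)}, and that $T$ is strictly local with
residue field $k$. Then the map $G(T) \to G(k) \times_{F(k)} F(T)$ is
surjective in path components.
\end{corollary}

\begin{proof}
Fix a point of $F(T)$, and let $H$ be the fibre of $G \to F$ over it,
regarded as a presheaf on $T$-algebras. Then $H$ satisfies (S) and
(U), and is formally smooth over $\Spec T$. By Theorem \ref{th 4}, a
given point of $H(k)$ lifts to a finitely presented affine $T$-scheme
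$V$ which is formally smooth over $H$. The scheme $V$ is then smooth
over $T$, so its $k$-point extends to a $T$-point.
\end{proof}

\section{Simplicial schemes}

An algebraic stack is {\it of finite presentation} if it is locally of
finite presentation, it is quasi-compact, and all of its iterated
diagonals are quasi-compact. Say that a presheaf $F$ {\it preserves
ultraproducts} if the maps $F(T_{\U}) \to \prod_{\U}F(T_{i})$ are weak
equivalences for all families of strictly local rings.

\begin{theorem}\label{th 12}
A stack $F$ over a commutative ring $R$ is algebraic and of finite
presentation if and only if it satisfies {\rm (S)} and preserves
ultraproducts.
\end{theorem}

\begin{proof}
Preservation of ultraproducts implies (U), so a stack with the two
properties is algebraic by Theorem \ref{th 2}. The first paragraph of
the proof of Lemma \ref{lem 8} then applies to all $F$-rings, whether
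based at $v$ or not. It gives an affine scheme which surjects onto
$F$, so $F$ is quasi-compact. The path stacks of $F$ have the same two
properties, and so all iterated diagonals are quasi-compact.

Conversely, suppose that $F$ is algebraic and of finite presentation,
with affine atlas $V$. Any family of points of the spaces $F(T_{i})$
lifts to $V$, and so comes from $V(T_{\U})$. The comparison map is
therefore surjective in path components. Two points of $F(T_{\U})$
come from $F(\prod_{S}T_{i})$ for some $S \in \U$, and their path
stack is of finite presentation over $\prod_{S}T_{i}$. One finishes by
iterating, as in the proof of Lemma \ref{lem 3}.
\end{proof}

\begin{corollary}\label{cor 13}
Suppose that $X$ is a simplicial scheme with each $X_{m}$ of finite
presentation over $R$, and that the stalks $X(T)$ are $n$-truncated
Kan complexes. Then $X$ has the local homotopy type of an algebraic
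stack if and only if it satisfies {\rm (S)}.
\end{corollary}

\begin{proof}
Each scheme $X_{m}$ preserves ultraproducts, and the degreewise
ultraproduct of a family of Kan complexes is their homotopy
ultraproduct.
\end{proof}

\begin{example}
Let $G$ be a groupoid in schemes of finite presentation, as in the
Introduction. For rings as in (S), the groupoid $G(C \times_{D} B)$ is
the strict pullback of $G(C) \to G(D) \leftarrow G(B)$, and it embeds
fully faithfully in the homotopy pullback. The stack of \'etale
$G$-torsors is therefore algebraic if and only if the following holds
for all such rings: for objects $b$ of $G(B)$ and $c$ of $G(C)$, every
arrow $b \to c$ of $G(D)$ is a composite $\gamma\beta$, where $\beta$
comes from an arrow of $G(B)$ with source $b$, and $\gamma$ comes from
an arrow of $G(C)$ with target $c$. When $G$ is smooth one can take
$\gamma$ to be an identity.
\end{example}

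Ultraproducts commute with Postnikov sections. Theorem \ref{th 12}
therefore also shows that an \'etale Postnikov section of an algebraic
stack of finite presentation, such as its sheaf of path components, is
algebraic exactly when it satisfies (S).

Objects which are not truncated still have smooth presentations. A
semi-simplicial object has face maps but no degeneracies. Write
$X(K)$ for the object of maps from a finite semi-simplicial set $K$ to
such an object $X$.

\begin{theorem}\label{th 15}
Suppose that a presheaf $F$ satisfies {\rm (S)} and {\rm (U)}. Then
$F$ is locally weakly equivalent to the realization of a
semi-simplicial scheme $X$ such that each $X_{m}$ is a disjoint union
of finitely presented affine schemes, and all horn maps
$X_{m} \to X(\Lambda^{m}_{j})$ are smooth and surjective.
\end{theorem}

\begin{proof}
Call a map a cover if it is formally smooth and is surjective in path
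components in each stalk. By Theorem \ref{th 4} and Corollary
\ref{cor 11}, every presheaf which satisfies (S) and (U) has a cover
by a disjoint union of finitely presented affine schemes. Construct
$X \to F$ inductively, by choosing such covers
\begin{equation*}
X_{m} \to X_{F}(\partial\Delta^{m}), \qquad \text{where} \quad
X_{F}(K) = X(K) \times_{F^{\vert K \vert}} F.
\end{equation*}
This is possible because the target is a finite limit of presheaves
which satisfy (S) and (U). The map $X \to F$ is a semi-simplicial
hypercover in each stalk, so it induces a stalkwise weak equivalence
from the realization \cite[\S A.5]{L2}.

For $K \subset K'$, the map $X_{F}(K') \to X_{F}(K)$ is a composite of
pullbacks of the chosen covers. Also, $X_{F}(K) = X(K)$ if
$\vert K \vert$ is contractible. The horn maps are therefore covers
between schemes which are locally of finite presentation, and so they
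are smooth and surjective.
\end{proof}

\section{Homotopy limits and non-abelian cohomology}

It is formal that finite homotopy limits of algebraic stacks are
algebraic. An infinite limit has no evident atlas when the transition
maps are not affine. The following result says that finiteness is the
only obstruction.

\begin{theorem}\label{th 16}
Suppose that the functor $F$ is obtained from algebraic stacks over a
commutative ring $R$ by iterated homotopy limits of arbitrary small
diagrams. If $F$ is truncated and preserves filtered colimits, then it
is an algebraic stack.
\end{theorem}

\begin{proof}
\'Etale descent and the conditions (S) and (P) are preserved by all
homotopy limits, and they hold for algebraic stacks by Lemma
\ref{lem 3}. Thus $F$ is a stack which satisfies (S) and (P), hence
(U), and Theorem \ref{th 2} applies.
\end{proof}

The stacks in the diagrams need not be locally of finite presentation,
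and there need not be a common bound on their truncation degrees.

\begin{example}
Suppose that $\mathcal{A}$ is a differential graded $R$-algebra. For
an $R$-algebra $A$, let $M_{\mathcal{A}}^{[a,b]}(A)$ be the space of
$\mathcal{A} \otimes^{L}_{R} A$-modules which are perfect over $A$,
with Tor amplitude in $[a,b]$. To\"en and Vaqui\'e \cite{TVa} prove
that this functor is an algebraic stack if $\mathcal{A}$ is
homotopically of finite presentation. Every $\mathcal{A}$ is a
filtered homotopy colimit of such algebras, and
$M_{\mathcal{A}}^{[a,b]}$ is the corresponding homotopy limit. For
arbitrary $\mathcal{A}$, it is therefore algebraic whenever it is
truncated and preserves filtered colimits.
\end{example}

Now suppose that $X$ is a quasi-compact, quasi-separated $R$-scheme,
and that $Y$ is a functor with \'etale descent. The non-abelian
cohomology functor $\mathbf{H}(X,Y)$ sends $A$ to the space of maps
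$X \otimes_{R} A \to Y$. Its path components are those of the cocycle
category from $X \otimes_{R} A$ to $Y$ \cite{J2}. Let
$\mathcal{K}_{X}$ be the smallest class which is closed under homotopy
limits and contains all $Y$ such that $\mathbf{H}(X,Y)$ is algebraic.

\begin{corollary}\label{cor 18}
Suppose that $Y \in \mathcal{K}_{X}$ is truncated and preserves
filtered colimits. Then $\mathbf{H}(X,Y)$ is an algebraic stack,
locally of finite presentation over $R$.
\end{corollary}

\begin{proof}
The functor $\mathbf{H}(X,\ )$ preserves homotopy limits. By Zariski
descent, $\mathbf{H}(X,Y)$ is a finite limit of functors
$A \mapsto Y(A \otimes_{R} A')$, so it is truncated and preserves
filtered colimits. Now apply Theorem \ref{th 16}.
\end{proof}

If $X$ is flat over $R$ and $R\Gamma(X,\mathcal{O})$ is a perfect
complex, then $\mathbf{H}(X,K(\mathbb{G}_{a},n))$ is the algebraic
stack associated to a shift of this complex. In this case
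$\mathcal{K}_{X}$ contains all of To\"en's affine stacks \cite{To},
which are the iterated limits of the objects $K(\mathbb{G}_{a},n)$. No
properness is needed for this. If $X$ is proper, flat and of finite
presentation, then $\mathcal{K}_{X}$ also contains the quasi-separated
Artin stacks with affine stabilizers which are locally of finite
presentation \cite{HR2}, and so it contains all limits built from the
two kinds of objects.

\section{Rigidity}

A presheaf $F$ is {\it rigid} if $F(T) \to F(k)$ is a weak equivalence
for each strictly local ring $T$ with residue field $k$. Say that $F$
is {\it nil invariant} if it takes square zero surjections of strictly
local rings to weak equivalences. Nil invariance is usually much the
easier of the two properties to check, and (U) is exactly the
difference between them.

\begin{corollary}\label{cor 19}
A presheaf $F$ is rigid if and only if it is nil invariant and
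satisfies {\rm (U)}.
\end{corollary}

\begin{proof}
Both conditions are immediate for a rigid presheaf. Conversely, a nil
invariant presheaf satisfies (S) and is formally smooth over
$\Spec R$. If it also satisfies (U), then $F(T) \to F(k)$ is
surjective in path components by Corollary \ref{cor 11}. The same
argument applies to all iterated path presheaves over $T$, so this map
is a weak equivalence.
\end{proof}

\begin{remark}
Suppose that $G$ is a reductive group over an algebraically closed
field in which the prime $\ell$ is invertible, and consider the sheaf
with stalks $H_{n}(G(T),\mathbb{Z}/\ell)$. This sheaf is nil
invariant, because $G(B) \to G(A)$ is surjective with uniquely
$\ell$-divisible abelian kernel for each square zero surjection
$B \to A$. Its rigidity for all $n$ would imply the
Friedlander--Milnor isomorphism conjecture for $G$ \cite{J1}.
Corollary \ref{cor 19} shows that this rigidity is equivalent to the
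boundedness condition (U), in the spirit of Beke's isoperimetric form
of the conjecture \cite{Be}. We do not prove (U) in this case.
\end{remark}

\end{document}
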